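\documentclass[10pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\Em}{\mathbf E}
\newcommand{\GNd}{\mathsf G_{N,d}}
\newcommand{\Od}{\Omega_{\rm del}}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\sd}{\mathsf d}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sw}{\mathsf w}
\newcommand{\spp}{\mathsf p}
\newcommand{\la}{\lambda}
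\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\OO}{\mathrm O}
\newcommand{\oo}{\mathrm o}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Eigenvalue Rigidity of Random $d$-regular Graphs\\ with Optimal Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\la_1\ge\dots\ge\la_N$ be the normalized adjacency eigenvalues of a uniformly random $d$-regular graph, where $d\ge3$ is fixed. We determine how unlikely it is that eigenvalue rigidity fails.
(i) For $N^{\e}\le n\le N/(4d)$, the eigenvalue counting function deviates somewhere by $n$ from its Kesten--McKay value with probability $N^{-\Theta(n)}$.
(ii) For $N^{-2/3}\ll\kappa\le N^{-1/2-\e}$, each of the events $\la_2\le2-\kappa$ and $\la_N\ge-2+\kappa$ has probability $\exp(-(1+\oo(1))\cA^2N^2\kappa^3/24)$, where $\cA=d(d-1)/(d-2)^2$. Their intersection has twice this exponent. For $\la_N$ the threshold $N^{-1/2}$ is optimal.
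In particular, there are $d$-regular graphs of every large admissible size whose nontrivial adjacency eigenvalues have modulus at most $2\sqrt{d-1}-N^{-1/2-\e}$.
\end{abstract}

{\hypersetup{linkcolor=black}\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction and Main Results}

\subsection{Introduction}
Fix $d\ge3$ and let $Nd$ be even. We write $\bP$ for the uniform measure on the set $\GNd$ of simple $d$-regular graphs on $N$ labelled vertices. If $A$ is the adjacency matrix of $\cG\in\GNd$, we put $q=\sqrt{d-1}$ and $H=A/q$, with eigenvalues $d/q=\la_1\ge\la_2\ge\dots\ge\la_N$. The Kesten--McKay density and its classical locations $\gamma_i$ are given by
\[
\rho_d(x)=\Big(1+\frac1{d-1}-\frac{x^2}d\Big)^{-1}\frac{\sqrt{[4-x^2]_+}}{2\pi},\qquad \int_{\gamma_i}^2\rho_d(x)\,\rd x=\frac iN .
\]

Friedman \cite{Fri} proved that $\la_2,|\la_N|\le2+\oo(1)$ with high probability; see \cite{Bor,CGTV} for other proofs. Building on \cite{BHY}, Huang and Yau \cite{HY} showed that $|\la_i-\gamma_i|\le N^{-c}$ for all $i\ge2$, and that all eigenvectors are delocalized. Huang, McKenzie and Yau \cite{HMY1,HMY2} reduced the error to $N^{-2/3+\e}\min\{i,N+1-i\}^{-1/3}$. They also proved \cite[Theorem 1.2]{HMY2} that each of
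\begin{equation}\label{e:TW}
(\cA N)^{2/3}(\la_2-2),\qquad -(\cA N)^{2/3}(\la_N+2),\qquad\text{where }\cA=\frac{d(d-1)}{(d-2)^2},
\end{equation}
converges in law to the Tracy--Widom distribution $\mathrm{TW}_1$. Bulk universality was recently obtained in \cite{HHW,OAI}.

The rigidity theorems of \cite{HY,HMY1,HMY2} allow a polynomially small exceptional probability. It becomes $\OO(N^{-D})$, for any fixed $D$, after conditioning the graph to be locally tree-like. A polynomial loss is unavoidable for the \emph{upper} tail of $\la_2$, because a bounded dense subgraph creates an outlier \cite{Fri,CGTV}. But such a subgraph neither moves many eigenvalues nor empties a neighborhood of the edge, and those events should be far less likely.

Little is known about them. Interlacing and the bounded differences inequality (see \cite{Wor}) bound the probability that the counting function fluctuates by $n$ by $C\exp(-cn^2/N)$, which says nothing for $n\le\sqrt N$. The left tail of $\mathrm{TW}_1$ at $-x$ is $\exp(-(1+\oo(1))x^3/24)$ \cite{RRV}, and bounds of this order hold at all scales for Gaussian ensembles \cite{LR}. The polynomial rate of convergence in \cite{HMY2} transfers this tail to regular graphs only for $x\le c(\log N)^{1/3}$.

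In this paper we find the order of the exponent in the rigidity theorem for every polynomial deviation of the counting function. At the edge we find the exact constant, up to the scale where it stops being universal.

\subsection{Statements of main results: eigenvalue statistics}
Let
\[
\cN(x)=\#\{i\ge2:\la_i\ge x\},\qquad D(x)=\cN(x)-N\int_x^\infty\rho_d(y)\,\rd y .
\]
None of the following results involves conditioning on the local geometry.

\begin{theorem}[Eigenvalue rigidity]\label{t:rigidity}
Fix $d\ge3$ and $\e>0$. There are $c,C>0$ such that, for $N$ large enough and every integer $n\ge N^\e$,
\begin{equation}\label{e:rigidity}
\bP\Big(\sup_x|D(x)|\ge n\Big)\le N^{-cn}.
\end{equation}
If moreover $n\le N/(4d)$, this probability is at least $N^{-Cn}$.
\end{theorem}

Thus, with probability at least $1-N^{-cn}$,
\[
|\la_i-\gamma_i|\le Cn\,N^{-2/3}\min\{i,N-i\}^{-1/3}\qquad\text{for all }2n\le i\le N-2n .
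\]

\begin{theorem}[Extremal eigenvalues]\label{t:edge}
Fix $d\ge3$ and $\e>0$. If $N^{2/3}\kappa\to\infty$ and $\kappa\le N^{-1/2-\e}$, then
\begin{align*}
\log\bP(\la_2\le2-\kappa)&=-(1+\oo(1))\,\cA^2N^2\kappa^3/24,\\
\log\bP(\la_N\ge-2+\kappa)&=-(1+\oo(1))\,\cA^2N^2\kappa^3/24,\\
\log\bP(\max\{\la_2,|\la_N|\}\le2-\kappa)&=-(1+\oo(1))\,\cA^2N^2\kappa^3/12.
\end{align*}
\end{theorem}

The last probability is in particular positive. The Ramanujan graphs supplied by \cite{HMY2} beat the bound $2\sqrt{d-1}$ by $N^{-2/3+\oo(1)}$, and we gain a power of $N$ over this margin.

\begin{corollary}
Fix $d\ge3$ and $\e>0$. For every large $N$ with $Nd$ even, there is a simple $d$-regular graph on $N$ vertices whose adjacency eigenvalues, apart from one eigenvalue $d$, have modulus at most $2\sqrt{d-1}-N^{-1/2-\e}$.
\end{corollary}

The exponent $1/2$ in Theorem \ref{t:edge} cannot be improved. Beyond it, the lower edge can be moved more cheaply by creating triangles.

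\begin{theorem}[Larger deviations]\label{t:beyond}
Fix $d\ge3$ and $0<\e<1/2$. There is $C>0$ such that, for $N$ large enough and $N^{-1/2}\le\kappa\le N^{-\e}$,
\[
\exp(-CN\kappa\log N)\le\bP(\la_N\ge-2+\kappa)\le\exp(-N^{1-\e}\kappa).
\]
The upper bound also holds for $\bP(\la_2\le2-\kappa)$.
\end{theorem}

Together, Theorems \ref{t:edge} and \ref{t:beyond} give
\[
-\log\bP(\la_N\ge-2+N^{-a})=N^{\min\{2-3a,\,1-a\}+\oo(1)}\qquad\text{for every }0<a<2/3.
\]
For $\la_2$ and $a<1/2$ we prove only an upper bound on the probability, and the true exponent remains open.

\subsection{Delocalization of eigenvectors}
A \emph{switching} replaces two disjoint edges $ij,kl$ by two non-edges $ik,jl$. The theorems above rest on a local law for a large class of non-uniform measures.

\begin{definition}
Let $\tau>0$ and $\La=N^\tau$. A strictly positive probability measure $\mu$ on $\GNd$ is \emph{tame} if $\mu(\cG')\le\La\mu(\cG)$ whenever $\cG$ and $\cG'$ differ by one switching.
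\end{definition}

\begin{theorem}[Eigenvector delocalization]\label{t:deloc}
There is $C=C(d)$ such that, for small $\tau>0$, large $N$ and every tame $\mu$, the following holds with $\mu$-probability at least $1-N^{-1+C\tau}$. Every unit eigenvector $u$ of $H$ satisfies $\|u\|_\infty\le N^{-1/2+C\tau}$.
\end{theorem}

\subsection{Comments on key ideas}
Delocalization fails with polynomial probability, so it cannot be assumed while estimating an exponentially rare event. We therefore tilt the measure until the rare event is typical, and prove delocalization for the tilted measure.

\emph{The local law.} Switchings go back to McKay \cite{McK} and were brought to local laws in \cite{BKY}. The tree extension and the averaged cavity Green's function $Q$ come from \cite{BHY,HY}. Those papers resample the whole boundary of a ball, which could change a tame measure by a superpolynomial factor. We switch only a bounded number of faulty boundary edges, and count the possible histories in the manner of Moser and Tardos \cite{MT}.

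\emph{The determinant ratio.} The ratio $R$ of the characteristic polynomials after and before a switching is quadratic in the Green's function. The average of $R-1$ is essentially the Kesten--McKay equation, while $\log R$ changes sign when the switching is reversed. Chatterjee's exchangeable pair method \cite{Cha}, in a moment form similar to \cite{BMP}, then gives the optimal error. Exact identities for a single switching are also used in \cite{HHW}.

\emph{The edge.} We tilt by a smoothed version of $e^{-b\la_2}$, with $b\asymp N^2\kappa^2$. Since $\la_2$ is convex in $H$, on delocalized graphs it agrees with a smaller function that is $N^{-1+C\tau}$-Lipschitz on all graphs. The resulting tilt is tame for $\kappa\le N^{-1/2-\e}$. Under it we derive the edge loop equation of \cite{HMY2,BH} with an additional point force. The solution is the hard wall profile of Dean and Majumdar \cite{DM}, and this locates $\la_2$. From the earlier spectral results on regular graphs we use only the tightness of \eqref{e:TW}.

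\subsection{Some notations}
The parameter $\tau$ is chosen last, small in terms of $d$ and $\e$. A constant $C$ in a power $\La^C$ depends only on $d$. The constants implicit in $\lesssim$, $\asymp$ and $\OO(\cdot)$ may also depend on $\e$, $\tau$ and other fixed parameters. We write $\cB_r(x)$ for the subgraph induced on the ball of radius $r$ about $x$. The distance $\sd(\cG,\cG')$ is the number of edges of $\cG$ that are not in $\cG'$.

Let $u_2,\dots,u_N\perp\mathbf1$ be orthonormal eigenvectors. Sums over $\alpha$ run from $2$ to $N$. For $z=E+\ri\eta$ put
\[
G(z)=\sum_\alpha\frac{u_\alpha u_\alpha^\top}{\la_\alpha-z},\qquad m=\frac1N\Tr G,\qquad \Psi^2=\frac1{N^2}\sum_\alpha\frac1{|\la_\alpha-z|^2}=\frac{\im m}{N\eta}.
\]
For any two graphs in $\GNd$ we have
\begin{equation}\label{e:basic}
G\mathbf1=0,\quad (H-z)G=I-\tfrac1N\mathbf1\mathbf1^\top,\quad G'-G=G(H-H')G',\quad \sum_y|G_{xy}|^2=\frac{\im G_{xx}}\eta .
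\end{equation}
Let $s=s(z)$ be the root of $s^2+zs+1=0$ with $|s|\le1$, and let $t=-s/q$. The Stieltjes transform of $\rho_d$ is $m_d=s/(1-t^2)$, and the Green's function of the $d$-regular tree is $m_dt^{\dist(x,y)}$.

\section{Switchings and Tree-like Graphs}

\subsection{Switchings}
A \emph{pair} is a tuple $\sigma=(i,j,k,l)$ in which $(i,j)$ and $(k,l)$ are oriented edges of $\cG$. We write $\av f$ for the average of $f(\cG,\sigma)$ over all $(Nd)^2$ pairs, and $\|f\|=\av{|f|^2}^{1/2}$. A function of one oriented edge is regarded as a function of $(i,j)$.

If the four vertices are distinct and $ik,jl$ are non-edges, the switched graph $\cG^\sigma$ satisfies
\begin{equation}\label{e:rank2}
H^\sigma=H-(uv^\top+vu^\top)/q,\qquad u=e_i-e_l,\quad v=e_j-e_k .
\end{equation}
The switching $\sigma^*=(i,k,j,l)$ undoes $\sigma$. We put $f^*(\cG,\sigma)=f(\cG^\sigma,\sigma^*)$. For a function $F$ of the graph we put $F^\sigma=F(\cG^\sigma)$ and $\Delta F=F^\sigma-F$.

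\subsection{Tree-like graphs}
Let $\ell=\lceil12\log_{d-1}\La\rceil$ and $L=4\ell+2$, so that $q^{-\ell}\le\La^{-6}$. Let $\Omega\subset\GNd$ consist of the graphs in which no connected subgraph with at most $L$ edges contains two cycles. In such a graph each $\cB_\ell(x)$ contains at most one cycle. A vertex $x$ is \emph{tree-like} if $\cB_{L+1}(x)$ is a tree. A pair is \emph{generic} if $k$ is tree-like and $i,j\notin\cB_{L+1}(k)$.

\begin{lemma}\label{l:tree}
Let $\mu$ be tame.
\begin{itemize}
\item[(i)] For every fixed $D$, with probability $1-\OO(N^{-D})$ all but $\La^C$ vertices are tree-like.
\item[(ii)] $\mu(\Omega^c)\le\La^C/N$.
\item[(iii)] If $\cG\in\Omega$ and $\sigma$ is generic, then $\sigma$ is a switching and $\cG^\sigma\in\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a cycle short if its length is at most $2L+3$. Let $X_r$ count the ordered $r$-tuples of vertex-disjoint short cycles. Given such a tuple, switch an edge $ij$ of the last cycle with an edge $kl$ lying on none of the cycles. There are at least $N$ ways to do so. The new graph contains the first $r-1$ cycles and a walk $k,i,\dots,j,l$ of length at most $2L+4$, and these data determine the old ones. A graph has at most $N\La^C$ such walks, so
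\[
\int X_r\,\rd\mu\le\La^{C+1}\int X_{r-1}\,\rd\mu .
\]
By Markov's inequality, a maximal family of disjoint short cycles has size at most $\La^{C+2}$ with probability $1-\OO(\La^{-r})$. Every vertex that is not tree-like lies within distance $3L+4$ of this family. This proves (i).

A graph outside $\Omega$ has a connected subgraph with at most $L$ edges that stays connected, and keeps a cycle, when some edge $ij$ is deleted. Switch $ij$ with an edge outside this subgraph. In the new graph all four vertices lie within distance $L+1$ of one short cycle. Hence $N\mu(\Omega^c)\le\La^C\int X_1\,\rd\mu$, which gives (ii).

For (iii), prune a forbidden subgraph of $\cG^\sigma$ until it has no leaves. It must contain $ik$ or $jl$. Follow this edge towards $k$, respectively $l$, and continue in the subgraph without backtracking. The walk descends the tree $\cB_{L+1}(k)$ and uses more than $L$ edges, a contradiction.
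\end{proof}

From now on $\mu\propto e^{-W}$ is tame. An event $\cE$ holds \emph{with overwhelming probability} (w.o.p.) if $\mu(\Omega\setminus\cE)=\OO(N^{-D})$ for every fixed $D$. Then $\mu(\cE)\to1$ by Lemma \ref{l:tree}. We write $X\prec Y$, or $X=\OO_\prec(Y)$, if $|X|\le\La^CY$ w.o.p. Estimates for general tame measures are uniform in $\mu$. We write $\Em F=\int_\Omega F\,\rd\mu$, and reserve $\bE$ for the uniform measure.

The graphs within $n$ switchings of a set have measure $\OO((\La N^2d^2)^n)$ times that of the set. So a statement that holds w.o.p.\ also holds w.o.p.\ for all graphs of $\Omega$ within a bounded number of switchings. We use this without further comment. All our random variables are polynomially bounded, and we omit errors $\OO(N^{-D})$ from expectations.

Let $\av\cdot_\circ$ and $\|\cdot\|_\circ$ be defined as above, with the sum restricted to switchings such that $\cG^\sigma\in\Omega$. By Lemma \ref{l:tree}, the omitted fraction of pairs is $\OO_\prec(1/N)$. The involution $(\cG,\sigma)\mapsto(\cG^\sigma,\sigma^*)$ gives
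\begin{equation}\label{e:exchange}
\Em\av{f^*}_\circ=\Em\av{e^{-\Delta W}f}_\circ .
\end{equation}
With $\sw=1-\tanh(\Delta W/2)$, the product $\mu(\cG)\sw$ is invariant under this involution. Hence
\begin{equation}\label{e:antisym}
\Em\av{\sw f}_\circ=0\qquad\text{whenever }f^*=-f .
\end{equation}

\subsection{Tree extension}
For $\cG\in\Omega$ and a vertex $o$, let $\phi_o(x)=m_d\sum t^{|\gamma|}$. The sum is over non-backtracking walks $\gamma$ from $o$ to $x$ inside $\cB_\ell(o)$. A graph with at most one cycle has at most two such walks of each length, so $|\phi_o(x)|\lesssim q^{-\dist(o,x)}$.

Let $A_o$ and $D_o$ be the adjacency and degree matrices of $\cB_\ell(o)$. The recursion for non-backtracking walks gives $(1-tA_o+t^2(D_o-1))\phi_o=se_o$. Since $-z=s+1/s$, this is equivalent to
\begin{equation}\label{e:phi}
(H-z)\phi_o=e_o+\frac1q\sum_{(l,a)}\phi_o(l)(e_a-te_l),
\end{equation}
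where $(l,a)$ runs over the edges with $l\in\cB_\ell(o)$ and $a\notin\cB_\ell(o)$. We call these the \emph{boundary edges}.

\section{Weak Local Law and Delocalization of Eigenvectors}

Let $C_0$ be a large constant, and let $K$ be large in terms of $C_0$ and $d$. Put
\[
\vartheta=\La^{-C_0},\quad \eta_0=\vartheta^{-10}/N,\quad \eta_1=\La^2\eta_0,\quad \mathbf D=\{z:|E|\le2K,\ \eta_0\le\eta\le2K\}.
\]
We write $G|_{ij}$ and $G|_\sigma$ for the principal $2\times2$ and $4\times4$ blocks of $G$, and measure them in the Euclidean norm. Define
\[
M(Q)=\begin{pmatrix}1/Q&1/q\\1/q&1/Q\end{pmatrix}^{-1},\qquad \Theta=\big\|G|_{ij}-M(s)\big\| .
\]
The matrix $M(s)$ has diagonal entries $m_d$ and off-diagonal entries $tm_d$.

\begin{theorem}\label{t:weak}
Let $\mu$ be tame. Then w.o.p., for all $z\in\mathbf D$,
\begin{equation}\label{e:weak}
\max_{x,y}|G_{xy}-\phi_x(y)|\le2\La^{-3},\qquad\Theta\le\vartheta^2/2 .
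\end{equation}
Moreover, uniformly for $\eta\ge\eta_1$, there is a random $Q=s+\oo(1)$ such that
\begin{equation}\label{e:variance}
\big\|G|_{ij}-M(Q)\big\|\prec\Psi .
\end{equation}
\end{theorem}

\subsection{Two key propositions}
Both propositions concern a fixed $z\in\mathbf D$ for which
\begin{equation}\label{e:apriori}
\max_{x,y}|G_{xy}(z)|\le\La\quad\text{w.o.p.}
\end{equation}
The exponents $C$ in their statements and proofs do not depend on $C_0$.

\begin{proposition}\label{p:entry}
Assume \eqref{e:apriori}. Then w.o.p., $\Theta\le\vartheta^2$ implies $\max_{o,y}|G_{oy}-\phi_o(y)|\le\La^{-3}$.
\end{proposition}

\begin{proposition}\label{p:variance}
There is a random function $Q(z)=s+\OO(\La^{-3})$, $N^3$-Lipschitz in $z$, with the following property. Assume \eqref{e:apriori}. Let $\Upsilon(\cG)\ge N^{-1/2}$ satisfy w.o.p.\ $\max_x\im G_{xx}/(N\eta)\le\Upsilon^2$, and $\Upsilon^\sigma\asymp\Upsilon$ whenever $\cG^\sigma\in\Omega$. Then w.o.p., $\Theta\le\vartheta^2/2$ implies
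\[
\big\|G|_{ij}-M(Q)\big\|+|1+zQ+Q^2|\le\La^C\Upsilon .
\]
\end{proposition}

Under \eqref{e:apriori}, the constant $\Upsilon=\La^{1/2}\vartheta^5$ is admissible. By \eqref{e:basic},
\begin{equation}\label{e:change}
|\Delta G_{ab}|\lesssim\La\max_{x\in\sigma}|G_{ax}|,\qquad \frac1N\sum_a\max_{x\in\sigma}|G_{ax}|^2\le4\Upsilon^2 .
\end{equation}
In particular $|\Delta\Theta|\le\La^2\vartheta^5$.

\subsection{Proof of Theorems \ref{t:weak} and \ref{t:deloc}}
At $\eta=2K$, the Neumann series of $(H-z)^{-1}$ at a tree-like vertex agrees with that of the tree up to order $\ell$. For large $K$ this gives $\Theta\le\vartheta^2/4$.

Suppose that \eqref{e:apriori} holds for all $\eta\ge\eta'$. Apply both propositions, with the constant $\Upsilon$, on a grid of mesh $N^{-10}$, and descend along a vertical line. As long as $\Theta\le\vartheta^2/2$, we have
\[
|Q-s|\,|Q-1/s|\le\La^C\vartheta^5 .
\]
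The distance $|s-1/s|=|z^2-4|^{1/2}$ is increasing in $\eta$, and $Q$ starts near $s$. By continuity $|Q-s|\le\La^C\vartheta^{5/2}$, and therefore $\Theta\le\La^C\vartheta^{5/2}\le\vartheta^2/4$. So the descent never stops, and \eqref{e:weak} holds for $\eta\ge\eta'$.

In particular $\max|G_{xy}|\lesssim1$ there. By \eqref{e:basic}, $|\partial_\eta G_{xy}|\le\max_a|G_{aa}|/\eta$. Hence \eqref{e:apriori} holds for $\eta\ge\eta'\La^{-1/2}$. After $\OO(1/\tau)$ repetitions we obtain \eqref{e:weak} on $\mathbf D$.

Let $\Od$ be the set of graphs all of whose unit eigenvectors $u\perp\mathbf1$ satisfy $\|u\|_\infty^2\le\La\eta_0$. If $u$ has eigenvalue $\la$, then $u(x)^2\le\eta_0\im G_{xx}(\la+\ri\eta_0)$. So $\Od$ holds w.o.p., which proves Theorem \ref{t:deloc}.

For $\cG,\cG'\in\Od$, the spectral decomposition and \eqref{e:basic} give
\begin{equation}\label{e:hyperbolic}
\im G_{xx}\le\La N\eta_0\im m,\qquad |m-m'|\le4\,\sd(\cG,\cG')\,\frac{\La\eta_0}\eta\sqrt{\im m\,\im m'} .
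\end{equation}
Thus $\Upsilon=(\La N\eta_0)^{1/2}\Psi$ is admissible when $\eta\ge\eta_1$, and \eqref{e:variance} follows. \qed

\subsection{Proof of Proposition \ref{p:entry}}
Fix $o,y$ and a large integer $n$. Let $\cG_0\in\Omega$ satisfy $\Theta\le\vartheta^2$ and $|G_{oy}-\phi_o(y)|>\La^{-3}$. Discarding a negligible set, we may assume that \eqref{e:apriori} and the conclusion of Lemma \ref{l:tree}(i) hold for all graphs of $\Omega$ within $n$ switchings of $\cG_0$.

For a boundary edge $(l,a)$ put $h_{la}=G(e_a-te_l)$. Given a set $S$ of vertices, call $(l,a)$ \emph{faulty} if $|h_{la}(x)|>\La^2\vartheta$ for some $x\in S\setminus\{a\}$. Such an $x$ is a \emph{witness}.

Start with $S_0=\{y\}$. At step $r$, take the first faulty edge $(l_r,a_r)$ of $(\cG_r,S_r)$ and its first witness $x_r$. Apply any generic switching $(l_r,a_r,c_r,b_r)$, which creates the edges $l_rc_r$ and $a_rb_r$. Call the result $\cG_{r+1}$, and add the four vertices to $S_r$ to get $S_{r+1}$. Along such a trajectory, $\cB_\ell(o)$ and $\phi_o$ do not change, $\cG_r\in\Omega$, and $\Theta\le2\vartheta^2$.

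\emph{Step 1: a faulty edge always exists.} Suppose there is none at a step $r<n$. Apply the Green's function $G^{(r)}$ of $\cG_r$ to \eqref{e:phi}. At most $d$ boundary edges end at a given vertex, so
\[
|G^{(r)}_{xo}-\phi_o(x)|\lesssim\La^C\vartheta+\La q^{-\ell}\lesssim\La^{-5}\qquad(x\in S_r).
\]
The switched vertices are at distance at least $\ell$ from $o$, so $|G^{(r)}_{xo}|\lesssim\La^{-5}$ for each of them. The resolvent identity gives $|G^{(0)}_{yo}-G^{(r)}_{yo}|\lesssim\La^{-4}$, contradicting the choice of $\cG_0$. Hence at least $N^n$ trajectories of length $n$ start at $\cG_0$.

\emph{Step 2: a faulty edge leaves an atypical edge behind.} Drop the index $r$, and let $G$ and $G'$ belong to $\cG_r$ and $\cG_{r+1}$. Suppose that
\begin{equation}\label{e:typical}
\big|G'|_{ab}-M(s)\big|\le\vartheta,\qquad |G'_{vw}|\le\vartheta\quad\text{for }v\in\{a,b\},\ w\in\{l,c,x\}.
\end{equation}
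Then $h'=G'(e_a-te_b)$ equals $s+\OO(\vartheta)$ at $a$, and is $\OO(\vartheta)$ at $b,l,c,x$. Up to a constant vector and a vector of $\ell^1$-norm $\OO(\vartheta)$,
\[
(H-z)h'=e_a-te_b+\tfrac sq(e_l-e_b)=e_a-te_l .
\]
Applying $G$ gives $h_{la}(x)=h'(x)+\OO(\La\vartheta)=\OO(\La\vartheta)$, so $x$ is not a witness. Therefore \eqref{e:typical} fails. Given $\cG_{r+1},l,c,x$, Chebyshev's inequality and \eqref{e:basic} leave $\OO(N\vartheta^2)$ choices for the edge $(a,b)$.

\emph{Step 3: counting trajectories with a given endpoint.} Suppose that $x_r=c_j$ with $j<r$. Then either $l_jc_j$ is still an edge of $\cG_{r+1}$, or $c_j=a_{j'}$ for some $j<j'<r$. So every witness is of one of two kinds:
\begin{itemize}
\item it is $y$, or it lies in the ball $\cB_{\ell+1}(o)$ of $\cG_{r+1}$;
\item it equals $a_j$ or $b_j$ for some $j<r$.
\end{itemize}
Fix the kind of each witness and, for the second kind, the letter and the index $j$. There are $\OO_n(1)$ such patterns.

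Color the steps with the colors $*,\mathsf a,\mathsf b$. Call a step \emph{pinned} if it has color $*$ and its witness is of the first kind, or is $a_j$ with $j$ colored $\mathsf a$, or is $b_j$ with $j$ colored $\mathsf b$. A random coloring pins each step with probability at least $1/9$. Fix a coloring with at least $n/9$ pinned steps.

Given $\cG_n$, first choose $a_j$ for the steps colored $\mathsf a$ and $b_j$ for those colored $\mathsf b$, in $N$ ways each. Then undo the switchings in reverse order. At each step there are at most $\La^C$ choices for $(l_r,c_r)$ and for a witness of the first kind. For $(a_r,b_r)$ there are at most $d$ choices if the color is $\mathsf a$ or $\mathsf b$. There are $\OO(N\vartheta^2)$ choices if the step is pinned, and at most $Nd$ otherwise. So at most $(N\La^C)^n\vartheta^{2n/9}$ trajectories end at $\cG_n$.

Finally $\mu(\cG_0)\le\La^n\mu(\cG_n)$. The graphs $\cG_0$ therefore have total measure at most $\La^{(C+1)n}\vartheta^{2n/9}$, which is at most $\La^{-n}$ for large $C_0$. Since $n$ is arbitrary, a union bound over $o,y$ finishes the proof. \qed

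\subsection{Proof of Proposition \ref{p:variance}}
Let $\epsilon=2\La^{-3}$. Project $G|_{ij}$ onto the ball of radius $\epsilon$ about $M(s)$, and write the inverse of the projected matrix as
\[
\begin{pmatrix}1/x_{ij}&1/q+y_{ij}\\1/q+y_{ij}&1/x_{ji}\end{pmatrix}.
\]
Then $x_{ij}$ and $y_{ij}$ are Lipschitz functions of $G|_{ij}$, and $|x_{ij}-s|+|y_{ij}|\lesssim\epsilon$. Call the edge \emph{exceptional} if the projection moves $G|_{ij}$. When $\Theta\le\vartheta^2$, Proposition \ref{p:entry} leaves at most $\La^C$ exceptional edges. Put
\[
Q=\av{x_{ij}},\qquad\tilde x=x-Q,\qquad \check x_{ij}=\tilde x_{ji},\qquad U=\|\tilde x\|^2+\epsilon^{-2}\|y\|^2 .
\]
By \eqref{e:change}, a switching changes $Q$ and $\sqrt U$ by at most $\La^C\Upsilon$.

\emph{Step 1: a deterministic estimate.} Assume $\Theta\le\vartheta^2$. On a non-exceptional edge,
\[
G_{ij}/G_{ii}=-(1/q+y_{ij})x_{ji},\qquad 1/G_{ii}=1/x_{ij}-(1/q+y_{ij})^2x_{ji}.
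\]
Insert these into the $(i,i)$ entry of the second identity in \eqref{e:basic}. If no edge at $i$ is exceptional, we get
\[
\frac1{x_{ij}}=-z-(\mathsf Bx)_{ij}+\OO\Big(\sum_{j'\sim i}|y_{ij'}|+\frac1N\Big),\qquad (\mathsf Bx)_{ij}=\frac1{d-1}\sum_{j'\sim i,\,j'\ne j}x_{j'i}.
\]
The map $w\mapsto-1/(z+w)$ has derivative $s^2+\OO(\epsilon)$ for $w=s+\OO(\epsilon)$. Separating the mean from the fluctuation gives
\begin{equation}\label{e:recursion}
\|\tilde x-s^2\mathsf B\tilde x\|+|1+zQ+Q^2|\lesssim\varrho:=\epsilon\|\tilde x\|+\|y\|+\La^CN^{-1/2}.
\end{equation}
At each vertex, $\mathsf B\tilde x$ is obtained from $\check x$ by a symmetric $d\times d$ matrix with eigenvalues $1$ and $-1/(d-1)$. Since $d\ge3$ and $|s|\le1$,
\[
\|\mathsf B\tilde x-\check x\|^2\lesssim\|\tilde x\|^2-\|\mathsf B\tilde x\|^2\lesssim\varrho\|\tilde x\| .
\]
Combining this with \eqref{e:recursion},
\begin{equation}\label{e:reflect}
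\|\tilde x-s^2\check x\|^2\lesssim\epsilon U+\La^C/N .
\end{equation}

\emph{Step 2: one switching.} Let $\gamma$ be the largest $|G_{ab}|$ with $a\in\{i,j\}$ and $b\in\{k,l\}$, increased by $1$ if either edge is exceptional. Then $\av{\gamma^2}\le\La^C\Upsilon^2$ when $\Theta\le\vartheta^2$. We claim that
\begin{equation}\label{e:cavity}
|y_{ij}|+|x_{ij}-x^\sigma_{ik}|+|x_{kl}-x^\sigma_{ki}|\lesssim\gamma+\gamma^* .
\end{equation}
This is trivial unless $\gamma+\gamma^*$ is small. In that case both $4\times4$ blocks are invertible, and the resolvent identity gives
\begin{equation}\label{e:blocks}
(G|_\sigma)^{-1}-(G^\sigma|_\sigma)^{-1}=(H-H^\sigma)|_\sigma .
\end{equation}
The entries $(i,j)$, $(i,i)$ and $(k,k)$ of this identity give \eqref{e:cavity}.

The two edges of a pair are independent, so $\|\tilde x\|^2\le\av{|\tilde x_{ij}-s^2\tilde x_{kl}|^2}$. Let $f=|\tilde x_{ij}-s^2\tilde x_{ji}|^2+\epsilon^{-2}\gamma^2$. By \eqref{e:cavity} and \eqref{e:reflect},
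\[
U\lesssim\av{f^*}_\circ+\La^C\Upsilon^2,\qquad\av f\lesssim\epsilon U+\La^C\Upsilon^2 .
\]

\emph{Step 3: moments.} Let $Z=U/\Upsilon^2+\La^{C'}$, with $C'$ large. Then $Z^\sigma\asymp Z$, and on $\{\Theta\le\vartheta^2\}$ we have
\[
Z\lesssim\av{(f/\Upsilon^2)^*}_\circ+\La^{C'},\qquad\av{f/\Upsilon^2}\lesssim\epsilon Z .
\]
Fix $p$ and an integer $n\ge2p/\tau$. For $0\le r\le n$, let $\cE_r=\{\Theta\le(1+r/n)\vartheta^2/2\}$ and $a_r=\Em[Z^p\mathbf1_{\cE_r}]$. A switching maps $\cE_r$ into $\cE_{r+1}$. By \eqref{e:exchange} and tameness,
\[
a_r\lesssim\La\epsilon\,a_{r+1}+\La^{C'}a_r^{1-1/p},\qquad\text{and hence}\qquad a_r\le\La^{-1}a_{r+1}+\OO(\La^{C'p}).
\]
Since $a_n\le N^{2p}$, we get $a_0\lesssim\La^{C'p}$. As $p$ is arbitrary, $U\prec\Upsilon^2$ on $\cE_0$. Together with \eqref{e:recursion}, this proves the proposition. \qed

\section{Eigenvalue Rigidity}

\subsection{The determinant ratio}
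For a pair $\sigma$, with $u,v$ as in \eqref{e:rank2} and $G_{uv}=u^\top Gv$, define
\begin{equation}\label{e:R}
R(z)=(1-G_{uv}/q)^2-G_{uu}G_{vv}/q^2 .
\end{equation}
If $\sigma$ is a switching, then $R=\det(H^\sigma-z)/\det(H-z)$. Consequently
\begin{equation}\label{e:logR}
(\log R)^*=-\log R,\qquad \Delta m=-\partial_z\log R/N .
\end{equation}
The perturbation \eqref{e:rank2} has one positive and one negative eigenvalue, so $|\Delta\cN(x)|\le1$ for all $x$. It follows that $\sum_\alpha\Delta\log(z-\la_\alpha)$ has imaginary part in $(-\pi,\pi)$. It is thus the principal value of $\log R$.

Let
\[
P=m^2+q\mathsf g-\mathsf g^2,\qquad \mathsf g=q(1+zm)/d .
\]
As a polynomial in $m$, $P$ has leading coefficient $1-q^2z^2/d^2$, discriminant $q^4(z^2-4)/d^2$, and roots $m_d$ and $\hat m_d=1/(s-1/(q^2s))$.

\begin{lemma}\label{l:R}
Let $z\in\mathbf D$ and $\eta\ge\eta_1$. Put $X^\circ=G|_\sigma-\av{G|_\sigma}$. Then $\|X^\circ\|+\|\log R\|_\circ\prec\Psi$, and
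\begin{align}
q^2\av{R-1}&=-4P+\av{(X^\circ_{uv})^2-X^\circ_{uu}X^\circ_{vv}}+\OO_\prec(1/N),\label{e:meanR}\\
q^2\av{\log R}_\circ&=-4P+\OO_\prec(\Psi^2).\label{e:meanlogR}
\end{align}
\end{lemma}

\begin{proof}
The entries of $G$ between the two edges have mean zero and mean square $\Psi^2$. With \eqref{e:variance}, this gives $\|G|_\sigma-M(Q)\oplus M(Q)\|\prec\Psi$, and so $\|X^\circ\|\prec\Psi$.

For every $Q$, substituting $M(Q)\oplus M(Q)$ in \eqref{e:R} gives exactly $1$. Hence $\|R-1\|\prec\Psi$. By \eqref{e:weak}, both $R$ and $1/R=R^*$ are bounded. Thus $\log R=\OO(|R-1|)$ and $\log R=R-1+\OO(|R-1|^2)$.

Finally, $\av{G_{uu}}=\av{G_{vv}}=2m$ and $\av{G_{uv}}=2\mathsf g+\OO(1/N)$ by \eqref{e:basic}. This gives \eqref{e:meanR}. Since $\Psi^2\gtrsim1/N$, \eqref{e:meanlogR} follows.
\end{proof}

\subsection{Fluctuation averaging}
\begin{proposition}\label{p:strong}
Let $|E|\le K$ and $2\eta_1\le\eta\le K$, and assume that $|E|\le2+10\eta$ or $|z|\ge K$. Let $\mu\propto e^{-W}$ be tame. If $\|\Delta W\|_\circ\prec\mathsf k\Psi(z)$ for a deterministic $\mathsf k\ge1$, then
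\[
|m(z)-m_d(z)|\prec\frac{\mathsf k}{N\eta}.
\]
\end{proposition}

\begin{proof}
Let $\varpi=|m-m_d|+|z^2-4|^{1/2}$. Then $\im m\lesssim\varpi$ and $|\partial_mP|\lesssim\varpi$. Moreover,
\begin{equation}\label{e:stability}
|P|\asymp|m-m_d|\,\varpi\quad\text{w.o.p.}
\end{equation}
Away from $\pm2$, this follows from $m-m_d=\oo(1)$. Near $\pm2$ we have $-\im\hat m_d\asymp|z^2-4|^{1/2}\asymp|m_d-\hat m_d|$. Since $\im m>0$, this forces $|m-\hat m_d|\asymp\varpi$.

Put $\cE=\mathsf k\varpi/(N\eta)$ and $F=P^{p-1}\overline P^p$. Apply \eqref{e:antisym} to $f=(F+F^\sigma)\log R$. Using \eqref{e:meanlogR} and $|\sw-1|\le|\Delta W|$, we obtain
\[
\Em|P|^{2p}\lesssim\La^C\,\Em\big[\cE|P|^{2p-1}+\Psi\|\Delta F\|_\circ\big].
\]
By \eqref{e:logR} and Cauchy's estimate, $|\Delta m|\lesssim1/(N\eta)$ and $\|\Delta m\|_\circ\prec\Psi/(N\eta)$. By \eqref{e:hyperbolic}, $|\Delta m|\lesssim\varpi$. Hence $|\Delta P|\lesssim\varpi|\Delta m|\lesssim\cE$, and
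\[
\Psi\|\Delta F\|_\circ\prec\cE^2(|P|+\cE)^{2p-2}.
\]
Young's inequality gives $\Em|P|^{2p}\lesssim\La^{2pC}\Em\cE^{2p}$. Since $\varpi\lesssim|z^2-4|^{1/2}+|P|^{1/2}$, a second application of Young's inequality and Markov's inequality give
\[
|P|\prec\frac{\mathsf k}{N\eta}|z^2-4|^{1/2}+\Big(\frac{\mathsf k}{N\eta}\Big)^2 .
\]
Now use \eqref{e:stability}.
\end{proof}

We pass back to the uniform measure through the following observation:
\begin{equation}\label{e:back}
\text{if }\mu\propto e^{-W}\text{ and }\mu(\cE)\ge\tfrac12,\quad\text{then}\quad\bE e^{-W}\le2\,\bE[e^{-W}\mathbf1_\cE].
\end{equation}

\subsection{Proof of Theorem \ref{t:rigidity}}
We may assume $n\le N$ and $\e<1$. Define
\[
\mathcal L(z)=\sum_\alpha\log(z-\la_\alpha)-N\int\log(z-x)\rho_d(x)\,\rd x .
\]
Then $\mathcal L'=-N(m-m_d)$ and $\im\mathcal L(K)=0$. Also $\pi^{-1}\im\mathcal L(E+\ri\eta)$ is the Poisson average of $D$.

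We begin with a smoothing inequality, as in \cite{Bai}. The supremum $D^*$ of $|D|$ is its supremum over $[-2,2]$, and $D(x)-CNx$ is non-increasing. Take a point where $|D|$ is nearly maximal. Move it by $10\eta$ to the left if $D>0$ there, and to the right otherwise. The Poisson kernel gives mass more than $0.93$ to $[-10\eta,10\eta]$, so
\[
D^*\le\sup_{|E|\le2+10\eta}|\im\mathcal L(E+\ri\eta)|+CN\eta .
\]
Take $\eta_*=cn/N$ with $c$ small. By a net argument, it suffices to bound the probability that $|\im\mathcal L(E+\ri\eta_*)|\ge n/3$, for a fixed $|E|\le2+10\eta_*$.

Join $E+\ri\eta_*$ to $K$ by the polygonal path through $E+\ri K$ and $K+\ri K$. Cut its first segment at the heights $\eta_*N^{j\e/2}$, for $j\ge1$, that are less than $1$. This produces $\OO(1/\e)$ pieces. If a piece runs from $z_1$ to $z_2$, then
\[
\Psi(z_1)+\Psi(z_2)\lesssim N^{\e/2}\Psi(z)\qquad\text{for all $z$ on the piece}.
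\]
For all but the last piece, this holds because $\im m/\eta$ decreases and $\eta\im m$ increases in $\eta$. For the last piece, use $\im z_1\ge N^{-\e/2}$ and $\Psi^2\gtrsim1/N$.

Let $Y=\im\mathcal L(z_1)-\im\mathcal L(z_2)$ and $W=\mp Y\log\La/(2\pi)$. Since $\Delta Y=\im\log R(z_1)-\im\log R(z_2)$, we have $|\Delta Y|\le2\pi$. So $\mu\propto e^{-W}$ is tame, and by Lemma \ref{l:R} the hypothesis of Proposition \ref{p:strong} holds along the piece with $\mathsf k=N^{\e/2}$. On the part of the path with $\eta<2\eta_1$, which is near $K$, we use $|m-m_d|\lesssim1$. Integrating gives $Y\prec N^{\e/2}$ under $\mu$. By \eqref{e:back},
\[
\bE\La^{\pm Y/(2\pi)}\le2\La^{\La^CN^{\e/2}} .
\]
Choose $\tau$ so that $\La^C\le N^{\e/4}$. Markov's inequality gives $\bP(|Y|\ge c\e n)\le N^{-c'n}$. Summing over the pieces and the net proves \eqref{e:rigidity}.

For the lower bound, require $n+1$ prescribed sets of $d+1$ vertices to be cliques. Then $D(2)\ge n$. The asymptotics $|\GNd|\asymp(Nd-1)!!/(d!)^N$ of \cite{BC} show that this has probability at least $N^{-Cn}$. \qed

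\subsection{A first bound at the edge}
Let $I(y)=\min\{N^2y^3,Ny\}$ and $\mathsf L=4\La\eta_0$.

\begin{proposition}\label{p:crude}
Fix $c>0$. For $0<y\le1$ and $z=\pm2+\ri y$,
\begin{align}
\bP\big(\Od\cap\{|m(z)-m_d(z)|\ge c\sqrt y\}\big)&\lesssim\exp(-\La^{-C}I(y)),\label{e:crude1}\\
\bP(\la_2\le2-y)+\bP(\la_N\ge-2+y)&\lesssim\exp(-\La^{-C}I(y)).\label{e:crude2}
\end{align}
\end{proposition}

The estimate \eqref{e:crude2} contains the upper bounds of Theorem \ref{t:beyond}.

\begin{proof}
Let $J=\La^{-C'}I(y)$ with $C'$ large. We may assume $J\ge1$, so that $Ny^{3/2}\ge\La^{C'/2}$. Put $\Phi=\log(1+|m-m_d|/\sqrt y)$.

For positive numbers, $|\log(a/a')|\le|a-a'|/\sqrt{aa'}$. Thus \eqref{e:hyperbolic} shows that $\Phi$ is $\La^C/(Ny)$-Lipschitz on $\Od$ for the distance $\sd$. Extend it from $\Od$ to $\GNd$ with the same Lipschitz constant \cite{McS}. Then $\mu\propto e^{J\Phi}$ is tame, and
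\[
J\|\Delta\Phi\|_\circ\prec J\Psi/(Ny^{3/2}).
\]
Proposition \ref{p:strong} gives $|m-m_d|\prec1/(Ny)+J/(N^2y^{5/2})$ under $\mu$. For large $C'$ this implies $\Phi\le1/\La$ w.o.p. By \eqref{e:back}, $\bE e^{J\Phi}\le2e^{J/\La}$, and \eqref{e:crude1} follows.

Now let $\mathcal S=\{\la_2\le2-y\}$, which we may assume is nonempty. The measure $\mu\propto e^{-\sd(\cdot,\mathcal S)}$ is tame. For $\cG\in\Od$, testing against its second eigenvector gives $\la_2(\cG')\ge\la_2(\cG)-\mathsf L\,\sd(\cG,\cG')$ for every $\cG'$. By \eqref{e:back},
\[
\bP(\mathcal S)\le\bE e^{-\sd(\cdot,\mathcal S)}\le2\,\bP(\Od\cap\{\la_2\le2-y/2\})+2e^{-y/(2\mathsf L)} .
\]
If $\la_2\le2-y/2$, then $\im m(2+\ri\eta)/\eta$ varies by a factor of at most $2$ on $0<\eta\le y/2$. In contrast, $\im m_d(2+\ri\eta)/\eta\asymp\eta^{-1/2}$. So for small constants $c',c$, we have $|m-m_d|\ge c\sqrt\eta$ at one of the heights $\eta=y/2$ and $\eta=c'y$. Now apply \eqref{e:crude1}. The lower edge is treated in the same way.
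\end{proof}

\section{Proof of Theorem \ref{t:edge}: Extremal Eigenvalues}

We may assume $\e\le1/8$. Throughout this section $N^{-2/3}\ll\kappa\lesssim N^{-1/2-\e}$, and
\[
b=\frac{\cA^2N^2\kappa^2}8,\qquad h\asymp\frac\kappa\La,\qquad\psi=(N\sqrt\kappa)^{-1/2},\qquad\omega=N^{-2\e}.
\]
We will use the relations
\[
\kappa\lesssim\psi\lesssim\sqrt\kappa,\qquad \sqrt\kappa\,\psi^2=1/N,\qquad N\kappa^2+\sqrt\kappa+\frac1{N\kappa}\lesssim\omega .
\]
Define
\[
\xi_\pm=h\log\sum_\alpha e^{\pm\la_\alpha/h}-2 .
\]
These exceed $\la_2-2$ and $-\la_N-2$, respectively, by at most $h\log N=\oo(\kappa)$. Let $\xi$ be $\xi_+$, $\xi_-$ or $\xi_++\xi_-$. The edges that occur in $\xi$ are called \emph{tilted}, and $\mathsf n\in\{1,2\}$ is their number.

The function $\xi_+$ is convex in $H|_{\mathbf1^\perp}$. Its gradient is $\sum_\alpha\spp_\alpha u_\alpha u_\alpha^\top$, where
\[
\spp_\alpha=\spp(\la_\alpha),\qquad\spp(w)=e^{w/h}\Big/\sum_\alpha e^{\la_\alpha/h}.
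\]
Hence $\xi_+(\cG')\ge\xi_+(\cG)-\mathsf L\,\sd(\cG,\cG')$ for $\cG\in\Od$ and \emph{every} $\cG'$. The same holds for $\xi_-$. Therefore
\[
\tilde\xi(\cG)=\min_{\cG'}\{\xi(\cG')+2\mathsf L\,\sd(\cG,\cG')\}
\]
is $2\mathsf L$-Lipschitz, is at most $\xi$, and equals $\xi$ on $\Od$. We take $W=b\tilde\xi$. Then $|\Delta W|\le\La^CN\kappa^2$, so $\mu\propto e^{-W}$ is tame.

\begin{proposition}\label{p:location}
At each tilted edge, $\xi_\pm/\kappa\to-1$ in $\mu$-probability.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:edge}]
For fixed $v\ge0$, let $\mu_v\propto e^{-v^2b\tilde\xi}$ and $\varphi(v)=(\mathsf nb\kappa)^{-1}\log\bE e^{-v^2b\tilde\xi}$. Under $\mu_v$ we have $\tilde\xi/\kappa\to-\mathsf nv$ in probability. For $v>0$ this is Proposition \ref{p:location} with $v\kappa$ in place of $\kappa$. For $v=0$ it follows from \eqref{e:TW}.

Let $v<v'$. Write the ratio of the two normalizing constants as an expectation under $\mu_v$, and its inverse as an expectation under $\mu_{v'}$. Since $b\kappa\to\infty$, we get
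\[
(v'^2-v^2)v-\oo(1)\le\varphi(v')-\varphi(v)\le(v'^2-v^2)v'+\oo(1).
\]
Summing over a fine partition gives $\varphi(v)\to\frac23v^3$.

Let $\cE$ be the event in the theorem that corresponds to $\xi$. On $\cE$ we have $\tilde\xi\le-(1-\oo(1))\mathsf n\kappa$. Markov's inequality gives
\[
\bP(\cE)\le\exp\big(\mathsf nb\kappa(\varphi(1)-1+\oo(1))\big).
\]
For $v>1$ we have $\mu_v(\cE)\to1$. Changing the measure gives
\[
\bP(\cE)\ge\exp\big(\mathsf nb\kappa(\varphi(v)-v^3-\oo(1))\big).
\]
Letting $v\downarrow1$, we conclude that $\log\bP(\cE)=-(1+\oo(1))\mathsf nb\kappa/3$. This is the claim.
\end{proof}

It remains to prove Proposition \ref{p:location}. Here $T(z,w)=N^{-2}\Tr G(z)G(w)$, and
\[
a=\frac{(d-2)^2}{d^2},\qquad\nu=\frac{(1-q^{-2})^2}{1+q^{-2}},\qquad c_1=\frac2{q(1-q^{-2})} .
\]
These constants satisfy $a=\nu^2/(1-q^{-2})^2$ and $q^2c_1^2\nu^2=4a$.

\subsection{A priori estimates}
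By \eqref{e:TW}, $\bE e^{-W}\ge\frac12e^{-b\kappa}$. Hence
\begin{equation}\label{e:upper}
\mu(\tilde\xi\ge y)\le2e^{-b(y-\kappa)}\qquad\text{for all }y .
\end{equation}
Let $Y=\max\{2-\la_2,2+\la_N\}$. On $\Od\cap\{Y\le y\}$, the density of $\mu$ with respect to $\bP$ is at most $2e^{b\kappa+2by}$.

Take $\kappa_0=\La^{C'}\kappa$ with $C'$ large. Since $b\lesssim\omega N$, the exponent in Proposition \ref{p:crude} exceeds $b\kappa_0$ and $by$ by a factor at least $\La$ for all $y\in[\kappa_0,1]$. Summing \eqref{e:crude2} over dyadic $y$ shows that $Y\le\kappa_0$ w.o.p. Then \eqref{e:upper} and \eqref{e:crude1} show that w.o.p., at each tilted edge,
\begin{equation}\label{e:edgeprior}
|\xi_\pm|\le2\kappa_0,\qquad|m(\pm2+\ri y)-m_d(\pm2)|\lesssim\sqrt y\quad(\kappa_0\le y\le1).
\end{equation}

The \emph{window} at a tilted edge consists of the $z$ with $|z\mp2|\le3\kappa_0$ such that either $|\im z|\ge h$ or $\pm\re z\ge\max_\alpha(\pm\la_\alpha)+h$. A switching moves the extreme eigenvalues by $\OO_\prec(1/N)$. So the window stays at distance $h/2$ from the spectra of the switched graphs.

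\begin{lemma}\label{l:window}
Uniformly for $z$ in the window, the entries of $G$ and $G^\sigma$ are w.o.p.\ bounded, and
\[
|m-m_d(\pm2)|\prec\sqrt\kappa,\quad|P|\prec\kappa,\quad\Psi+\|X^\circ\|\prec\psi,\quad\av{|X^\circ|^3}\prec1/N,\quad|\Delta m|\prec\psi^2 .
\]
In particular, the conclusions of Lemma \ref{l:R} hold there with $\psi$ in place of $\Psi$.
\end{lemma}

\begin{proof}
For $y\in[\kappa_0,1]$, we have $|\la_\alpha-z|\ge\La^{-C}|\la_\alpha-(\pm2+\ri\kappa_0)|$, and also $\im G_{xx}(\pm2+\ri y)\prec\sqrt y$ by \eqref{e:hyperbolic}. The spectral decomposition therefore gives $\Psi\prec\psi$ and $|\partial_zG_{xx'}|\prec\kappa^{-1/2}$. Integrating $|\partial_yG_{xx'}|\prec y^{-1/2}$ along the vertical line, we also get
\begin{equation}\label{e:holder}
|G_{xx'}(z)-G_{xx'}(\pm2+\ri y)|\prec\sqrt y .
\end{equation}
This gives the boundedness of the entries and the bounds on $m$ and $P$. The bound on $\Delta m$ follows from the resolvent identity and delocalization. Lemma \ref{l:R} bounds $\|X^\circ\|$ for $|\im z|\ge\eta_1$, and the derivative bound extends this across the real axis.

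Finally, $\|X^\circ(\pm2+\ri y)\|^2\prec1/(N\sqrt y)$. By \eqref{e:holder} and Chebyshev's inequality, the fraction of pairs with $|X^\circ(z)|\ge\La^C\sqrt y$ is $\OO_\prec(1/(Ny^{3/2}))$. Summing over dyadic $y$ gives $\av{|X^\circ|^3}\prec\sqrt\kappa\,\psi^2+1/N$.
\end{proof}

From now on $t=\pm1/q$ is frozen at its value at the relevant edge. Choose $Q=\mp1+\OO_\prec(\sqrt\kappa)$ so that $M(Q)$ has diagonal entries exactly $m$. Let $\Sigma$ be the $4\times4$ permutation matrix exchanging $i\leftrightarrow j$ and $k\leftrightarrow l$. Put
\begin{gather*}
X=G|_\sigma-M(Q)\oplus M(Q),\qquad\hat X=(1-t\Sigma)X(1-t\Sigma),\\
\sx=\hat X_{ik}+\hat X_{jl},\qquad\sy=\hat X_{ij}+\hat X_{kl},\qquad\chi=|X^\circ|+\psi,\qquad r=\sqrt\kappa\,\chi+\chi^2 .
\end{gather*}
The off-diagonal entry of $M(Q)$ is a simple root of $g\mapsto m^2+qg-g^2$, and it is close to $\mathsf g$. Hence $X=X^\circ+\OO_\prec(\kappa)$. By Lemma \ref{l:window}, for $z,w$ in the windows,
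\begin{equation}\label{e:remainder}
\av{\chi^2}\prec\psi^2,\qquad\av r\prec\kappa,\qquad\av{\chi(z)r(w)}\prec1/N .
\end{equation}

\begin{lemma}\label{l:expand}
For $z,w$ in the windows, and for switchings with $\cG^\sigma\in\Omega$,
\begin{gather}
\log R=c_1(\sx-\sy)+\OO_\prec(r),\label{e:linear}\\
2q^2c_1\av{\sx(z)\log R(w)}_\circ=16a\,T(z,w)+\OO_\prec(1/N).\label{e:cov}
\end{gather}
If $|\im z|\ge h$, then $\hat X^*=\hat X+\OO_\prec(r)$ as matrices indexed by the four vertices. In particular $\sx^*=\sy+\OO_\prec(r)$.
\end{lemma}

\begin{proof}
Expand \eqref{e:R} about $M(Q)\oplus M(Q)$, where it equals $1$, and freeze the coefficients at the edge. The linear term is
\[
-c_1\big((1+t^2)X_{uv}-t(X_{uu}+X_{vv})\big)=-c_1\hat X_{uv}=c_1(\sx-\sy),
\]
where we used $\Sigma u=v$. This proves \eqref{e:linear}.

The last assertion is trivial unless $|X|$ is small. In that case \eqref{e:blocks} holds, so $(G|_\sigma)^{-1}-\Sigma/q$ is invariant under the switching. On the other hand,
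\[
(G|_\sigma)^{-1}-\Sigma/q=1/Q-\hat X+\OO_\prec(\sqrt\kappa|X|+|X|^2).
\]
Since $|\Delta Q|\prec\psi^2$, the assertion follows.

Each term of $\sy$ depends on only one edge, and $\sx$ has mean zero over the other edge. Hence $\av{\sx(z)\sy(w)}=0$. If $t'$ is the frozen value for $w$, a direct computation gives
\[
\av{\sx(z)\sx(w)}=\frac2{N^2}\Tr G(z)G(w)\Big[\Big(1+tt'-(t+t')\frac Ad\Big)^2+\Big((1+tt')\frac Ad-t-t'\Big)^2\Big].
\]
For every fixed polynomial $\mathsf f$, we have
\begin{equation}\label{e:freeze}
N^{-2}\Tr G(z)G(w)\mathsf f(H)=\mathsf f(\pm2)T(z,w)+\OO_\prec(1/N),
\end{equation}
because $(H\mp2)G(z)=I-\mathbf1\mathbf1^\top/N+(z\mp2)G(z)$. If $t'=t$, the square bracket equals $\nu^2$ at the edge. If $t'=-t$, then $|z-w|\ge1$ and $T\prec1/N$. In both cases $\av{\sx(z)\sx(w)}=2\nu^2T+\OO_\prec(1/N)$. Now \eqref{e:cov} follows from \eqref{e:linear} and \eqref{e:remainder}.
\end{proof}

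\subsection{The effect of the tilt}
We state the remaining estimates at the upper edge, assuming that it is tilted. The lower edge is symmetric under $(z,m,t)\mapsto(-z,-m,-t)$. With $m_0=m_d(2)$, completing the square gives, in the window,
\begin{equation}\label{e:Pedge}
P=a\big((m-m_0)^2-\cA^2(z-2)\big)+\OO_\prec(\kappa^{3/2}).
\end{equation}

\begin{lemma}\label{l:tilt}
We have $\Em\|\Delta W\|_\circ^2\prec(\kappa/\psi)^2$. For $z$ in the upper window,
\begin{equation}\label{e:force}
2q^2c_1\av{\sx(z)\Delta W}_\circ=\frac{16ab}{N^2}\sum_\alpha\frac{\spp_\alpha}{\la_\alpha-z}+\OO_\prec(\omega\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Let $\oint$ denote $(2\pi\ri)^{-1}$ times the integral over the boundary of $[-K,\la_2+h]+\ri[-h,h]$. On this contour $|\spp|\le e$. Outside the window $|\spp|\le e^{-\La}$, so that part is negligible. Thus $\spp$ has total mass $\OO_\prec(\kappa)$ on the contour. By \eqref{e:logR} and integration by parts,
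\begin{equation}\label{e:contour}
h\big(e^{\Delta\xi_+/h}-1\big)=-\oint\spp(w)\log R(w)\,\rd w .
\end{equation}
The left side is at least $\Delta\xi_+$. Since $|\Delta\xi_+|\prec1/N$, it equals $\Delta\xi_++\OO_\prec(1/(N^2\kappa))$.

Multiply \eqref{e:contour} by $b\,\sx(z)$, average, and use \eqref{e:cov} together with
\[
-\oint\spp(w)T(z,w)\,\rd w=\frac1{N^2}\sum_\alpha\frac{\spp_\alpha}{\la_\alpha-z}.
\]
The errors are $\OO_\prec(b\kappa/N+b\psi/(N^2\kappa))=\OO_\prec(\omega\kappa)$. If the lower edge is also tilted, then $T\prec1/N$ on its contour, so it contributes only to the error. This proves \eqref{e:force}.

Next, \eqref{e:antisym} with $f=\Delta W$ gives
\[
\Em\|\Delta W\|_\circ^2\le3\,\Em\av{\Delta W\tanh(\Delta W/2)}_\circ=3\,\Em\av{\Delta W}_\circ .
\]
Since $b\sqrt\kappa/N\asymp(\kappa/\psi)^2$, it suffices to show that $\av{\Delta\xi_+}_\circ\le\La^C\sqrt\kappa/N$ w.o.p. By \eqref{e:contour}, \eqref{e:meanlogR} and \eqref{e:Pedge},
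\[
\av{\Delta\xi_+}_\circ\le\frac{4a}{q^2}\oint\spp\,(m-m_0)^2\,\rd w+\OO_\prec(\kappa\psi^2+\kappa^{5/2}).
\]
The error is $\OO_\prec(\sqrt\kappa/N)$. By residues,
\[
\oint\spp\,(m-m_0)^2\,\rd w=\frac1{N^2}\sum_{\alpha,\beta}\frac{\spp_\alpha-\spp_\beta}{\la_\alpha-\la_\beta}+\frac{2m_0}N ,
\]
where the quotient is a derivative when $\la_\alpha=\la_\beta$. Write $y=\la_\alpha-\la_\beta$. The quotient is at most $(\spp_\alpha+\spp_\beta)/h$, so
\[
\frac{\spp_\alpha-\spp_\beta}y=\frac{(\spp_\alpha-\spp_\beta)y}{y^2+h^2}+\OO\Big(\frac{(\spp_\alpha+\spp_\beta)h}{y^2+h^2}\Big).
\]
Summing over $\beta$, we find that the integral is
\[
\OO\Big(\frac1N\sum_\alpha\spp_\alpha|m(\la_\alpha+\ri h)-m_0|\Big)=\OO_\prec(\sqrt\kappa/N).\qedhere
\]
\end{proof}

\subsection{The loop equation}
Define the rescaled quantities
\[
S(\zeta)=\frac{m(2+\kappa\zeta)-m_0}{\cA\sqrt\kappa},\qquad x_N=\frac{\la_2-2}\kappa .
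\]

\begin{proposition}\label{p:loop}
Fix $\zeta_1,\dots,\zeta_n$ in the upper half plane. Let $F$ be a smooth function of $S(\zeta_1),\dots,S(\zeta_n)$ that grows at most quadratically, together with its first two derivatives. Then
\[
\Em\Big[\Big(S(\zeta_1)^2-\zeta_1-\frac1{4(\zeta_1-x_N)}\Big)F\Big]=\oo(1)\,\Em\Big[\Big(1+\sum_j|S(\zeta_j)|\Big)^3\Big].
\]
\end{proposition}

\begin{proof}
Let $z_j=2+\kappa\zeta_j$. Unmarked quantities are evaluated at $z=z_1$. We write $U\simeq V$ if $|\Em U-\Em V|\le\La^C\omega\kappa$. We have $|F|\prec1$ and $|\Delta F|\prec1/(N\kappa)\lesssim\min\{\psi,\omega\}$. By Lemma \ref{l:tilt} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:third}
\av{\chi\,(|\Delta W|+|\Delta F|)(\chi+|\Delta W|+|\Delta F|)}_\circ\simeq0 .
\end{equation}

\emph{Step 1: reversal of the switching.} Apply \eqref{e:antisym} to $(F+F^\sigma)\log R$. Expand $\sw$, and use $\log R=R-1-\frac12(\log R)^2+\OO(\chi^3)$. By \eqref{e:third} and \eqref{e:remainder},
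\[
2\av{R-1}F\simeq\av{V\log R}_\circ,\qquad V=(\log R+\Delta W)F-\Delta F .
\]
By Lemma \ref{l:expand} and \eqref{e:remainder}, we may replace the factor $\log R$ multiplying $V$ by $c_1(\sx-\sx^*)$. We have $V^*=-V-(\log R+\Delta W)\Delta F$. So \eqref{e:exchange} and \eqref{e:third} give $\av{\sx^*V}_\circ\simeq-\av{\sx V}_\circ$. Now \eqref{e:cov} and \eqref{e:force} yield
\begin{equation}\label{e:step1}
2q^2\av{R-1}F\simeq16a\Big(T(z,z)+\frac b{N^2}\sum_\alpha\frac{\spp_\alpha}{\la_\alpha-z}\Big)F-2q^2c_1\av{\sx\,\Delta F}_\circ .
\end{equation}

\emph{Step 2: the left side.} In \eqref{e:meanR} we may replace $X^\circ$ by $X$, at a cost $\OO_\prec(\kappa^2)$. Expand $X_{uv}^2-X_{uu}X_{vv}$. The product of an entry between the two edges and an entry within an edge has mean zero. The product of entries within different edges has mean $\OO_\prec(\kappa^2)$. What remains is
\[
-2\av{\det X|_{ij}}+\av{(G_{ik}+G_{jl})^2-4G_{il}G_{jk}}.
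\]
By \eqref{e:freeze}, the second average is
\[
2N^{-2}\Tr G^2(1-A^2/d^2)=2aT(z,z)+\OO_\prec(1/N).
\]
For the first, note that $\det X|_{ij}=(1-t^2)^{-2}\det\hat X|_{ij}$. By \eqref{e:exchange}, Lemma \ref{l:expand} and \eqref{e:freeze},
\[
\av{\det\hat X|_{ij}}F\simeq\av{\hat X_{ii}\hat X_{kk}-\hat X_{ik}^2}F\simeq-\nu^2T(z,z)F .
\]
Therefore $q^2\av{R-1}F\simeq(-4P+4aT(z,z))F$.

\emph{Step 3: rescaling.} Insert Step 2 and \eqref{e:Pedge} into \eqref{e:step1}, and recall that $2b/N^2=\cA^2\kappa^2/4$. We get
\[
\cA^2\kappa\Big(S(\zeta_1)^2-\zeta_1-\frac14\sum_\alpha\frac{\spp_\alpha}{\zeta_1-(\la_\alpha-2)/\kappa}\Big)F\simeq-T(z,z)F+\frac{q^2c_1}{4a}\av{\sx\,\Delta F}_\circ .
\]
The weights $\spp_\alpha$ concentrate within distance $h\log^2N=\oo(\kappa)$ of $\la_2$. So the sum equals $1/(\zeta_1-x_N)+\oo(1)$.

It remains to bound the right side without losing a power of $\La$. We have
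\[
\Psi(z_j)^2\lesssim\frac{\kappa\,|S(\zeta_j)|}{N\kappa^{3/2}},\qquad|T(z,z)|\le\Psi(z)^2 .
\]
Up to an error $\OO_\prec(\psi^2)$, the increment $\Delta F$ is linear in the quantities
\[
\frac{\Delta m(w)}{\cA\sqrt\kappa}=-\frac{\partial_w\log R(w)}{\cA N\sqrt\kappa},\qquad w\in\{z_j,\bar z_j\}.
\]
By \eqref{e:cov} and Cauchy's estimate, we may replace $2q^2c_1\av{\sx\,\partial_w\log R(w)}_\circ$ by $16a\,\partial_wT(z,w)$. The latter is $\OO(\Psi(z)\Psi(w)/\kappa)$. So, up to negligible terms, the right side is
\[
\OO\Big(\frac\kappa{N\kappa^{3/2}}\Big(1+\sum_j|S(\zeta_j)|\Big)^3\Big).
\]
Since $N\kappa^{3/2}\to\infty$ and $\La^C\omega\to0$, the proposition follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:location}}
Taking $F=\overline{S(\zeta)}^2$ in Proposition \ref{p:loop} gives $\Em|S(\zeta)|^4\lesssim1$. The functions $S$ map the upper half plane to itself, so they are tight for locally uniform convergence. Pass to a subsequence along which $(S,x_N)$ converges in law to $(S,x)$, with $x\in[-\infty,\infty]$. By uniform integrability,
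\begin{equation}\label{e:limit}
S(\zeta)^2=\zeta+\frac14\,\mathrm E\Big[\frac1{\zeta-x}\,\Big|\,S\Big].
\end{equation}
Let $x_*$ be the supremum of the support of the measure in the Nevanlinna representation of $S$. Then $x_*\le x$.

If that measure vanished, $S$ would be affine, contradicting the boundedness of $S(\zeta)^2-\zeta$ as $\zeta\to\ri\infty$. Hence $x\ge x_*>-\infty$. This applies to each tilted edge, so \eqref{e:upper} also gives $x<\infty$.

The function $S$ is analytic, real and non-decreasing on $(x_*,\infty)$. By \eqref{e:limit} and Stieltjes inversion, the conditional law of $x$ gives no mass to that interval. Thus $x=x_*$, and
\[
S(\zeta)^2=\frac{\zeta^2-x\zeta+1/4}{\zeta-x}.
\]
The right side tends to $+\infty$ at both ends of $(x,\infty)$. By monotonicity, $S$ runs from $-\infty$ to $+\infty$ and has a zero in this interval. That zero is a double root of the numerator. Hence $x^2=1$ and $x/2>x$, so $x=-1$. \qed

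\section{Proof of Theorem \ref{t:beyond}: Planting Triangles}

Only the lower bound remains. We show that a typical graph can be turned into one with $\la_N\ge-2+\kappa$ by $\OO(N\kappa)$ switchings. At most $N^{Cn}$ graphs lie within $n$ switchings of a given graph, so this proves the bound.

Put $\kappa_1=\kappa^{4/5}$, and let $\Pi$ be the spectral projection of $H$ onto $(-\infty,-2+\kappa_1]$. Apply Theorem \ref{t:weak} to the uniform measure, together with \eqref{e:crude1} and \eqref{e:TW}. With probability $1-\oo(1)$, the conclusion of Lemma \ref{l:tree}(i) holds, and
\begin{equation}\label{e:base}
\la_N\ge-2-\kappa,\qquad\max_x\Pi_{xx}\le\La^C\kappa^{6/5},\qquad\im G_{xx}(-2+\ri\eta)\lesssim\sqrt\eta+\La^{-3}.
\end{equation}
The last bound is for tree-like $x$ and $\kappa_1\le\eta\le1$. Fix such a graph, and take $\tau$ so small that $\La^{C+1}\kappa^{1/5}\to0$.

\subsection{One triangle}
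A \emph{site} is a non-backtracking path $p=(j,i,o,k,l)$. The switching $(i,j,k,l)$ creates the triangle $iok$. It adds $g_pg_p^\top-f_pf_p^\top$ to $H$, where
\[
f_p=\frac{e_i+e_j-e_k-e_l}{\sqrt{2q}},\qquad g_p=\frac{e_i-e_j+e_k-e_l}{\sqrt{2q}} .
\]
The matrices that count non-backtracking walks are polynomials in $A$. So there are polynomials $\mathsf f,\mathsf g$, depending only on $d$, such that
\[
\sum_pf_pf_p^\top=d(d-1)^3\,\mathsf f(H),\qquad\sum_pg_pg_p^\top=d(d-1)^3\,\mathsf g(H).
\]
On the infinite tree, $f_p$ and $g_p$ have spectral densities $\mathsf f\rho_d$ and $\mathsf g\rho_d$. They generate orthogonal invariant subspaces, since reflecting the path negates $f_p$ and fixes $g_p$.

Let $\alpha$ and $\beta$ be the Stieltjes transforms of these densities, viewed as functions of $t=-s/q$. The formula $m_dt^{\dist}$ for the tree gives
\[
1-\alpha=(1+t)(1+t+t^2),\qquad1+\beta=\frac{(1-t)(1-t^3)}{1+t}.
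\]
At $z=-2$ we have $t=-1/q$, so $0<\alpha<1$ and $\beta>0$.

Both $\alpha-\mathsf f(z)m_d$ and $\beta-\mathsf g(z)m_d$ are polynomials in $z=qt+1/(qt)$, and $\rd z/\rd t=0$ at $t=-1/q$. Since $m_d=-qt/(1-t^2)$, at this point
\[
c_*:=\frac{\mathsf g(-2)}{1+\beta}-\frac{\mathsf f(-2)}{1-\alpha}=\frac{\partial_t\log(1-t^3)^2}{\partial_tm_d}=\frac{6t^2(1-t^2)^2}{q(1-t^3)(1+t^2)}>0 .
\]
Below, $\alpha$ and $\beta$ denote their values at $z=-2$. Choose $\delta>0$ so small that $\alpha'=\alpha/(1-\delta)$ and $\beta'=\beta/(1-\delta)$ satisfy
\[
\alpha'<1,\qquad\frac{\mathsf g(-2)}{1+\beta'}-\frac{\mathsf f(-2)}{1-\alpha'}\ge\frac{c_*}2 .
\]

\subsection{Many triangles}
Let $y>0$ be a small constant. Choose a polynomial $\mathsf q$ with
\[
0\le\mathsf q(x)-1/\max\{x+2,y\}\le y\quad\text{on }[-d,d],
\]
and fix an integer $r>\deg\mathsf q+4$. Put $\rho=8\kappa/c_*$, and mark each site independently with probability $\rho/(d(d-1)^3)$. \emph{Keep} a marked site if all its vertices are tree-like and no other marked site is within distance $r$ of it. Let $\sum'$ denote the sum over kept sites. With probability $1-\oo(1)$ there are $\OO(N\kappa)$ of them. Switching all of them gives a simple graph, with matrix $H'$.

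We use two inequalities from \cite[Theorems 1.1 and 1.4]{Tro}. If $Y_p$ are independent $N\times N$ matrices with $0\le Y_p\le\mathsf r$ and $\|\sum\mathrm EY_p\|\le\mathsf m$, then
\begin{align*}
\mathrm P\Big(\Big\|\sum Y_p\Big\|\ge x\Big)&\le N(e\mathsf m/x)^{x/\mathsf r}\qquad(x\ge e\mathsf m),\\
\mathrm P\Big(\Big\|\sum(Y_p-\mathrm EY_p)\Big\|\ge x\Big)&\le2N\exp\Big(-\frac{x^2}{2\mathsf r(\mathsf m+x)}\Big).
\end{align*}
Here $\|\cdot\|$ is the operator norm. The sites split into $\OO(1)$ classes, within each of which they are kept independently. We apply the inequalities class by class.

\emph{Low modes.} Each site with tree-like vertices is kept with probability $(1+\oo(1))\rho/(d(d-1)^3)$. There are at most $\La^C$ other sites. By \eqref{e:base}, $|\Pi f_p|^2+|\Pi g_p|^2\le\La^C\kappa^{6/5}=\oo(\rho/\log N)$. The second inequality gives, with probability $1-\oo(1)$ and in operator norm,
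\begin{equation}\label{e:low}
{\sum}'\,\Pi f_pf_p^\top\Pi=\rho\,\mathsf f(-2)\Pi+\oo(\rho),\qquad{\sum}'\,\Pi g_pg_p^\top\Pi=\rho\,\mathsf g(-2)\Pi+\oo(\rho).
\end{equation}

\emph{High modes.} Let $B=(H+2)^{-1}\mathbf1(H+2>\kappa_1)$ and $B_1=B\,\mathbf1(H+2\le y)$. Then $B\le\mathsf q(H)+B_1$. Consider the vectors $f_p/\sqrt\alpha$ and $g_p/\sqrt\beta$ at the kept sites. Their Gram matrix with respect to $\mathsf q(H)$ is diagonal, and its entries are at most $1+\OO(y)$.

A dyadic sum of \eqref{e:base} gives $(B_1)_{xx}\lesssim\sqrt y$ for tree-like $x$. Apply the first inequality to $B_1^{1/2}(f_pf_p^\top+g_pg_p^\top)B_1^{1/2}$ times the indicator that $p$ is kept. Here $\mathsf r\lesssim\sqrt y$ and $\mathsf m\lesssim\rho/\kappa_1\lesssim N^{-\e/5}$. So, with probability $1-\oo(1)$, the Gram matrix with respect to $B_1$ has norm $\OO(\sqrt y)$. The implicit constants do not depend on $y$.

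Choosing $y$ small, we conclude that every real vector $w_1\in\ker\Pi$ satisfies
\begin{equation}\label{e:high}
{\sum}'\Big(\frac{(f_p^\top w_1)^2}{\alpha'}+\frac{(g_p^\top w_1)^2}{\beta'}\Big)\le\Big(1-\frac\delta2\Big)\,w_1^\top(H+2)w_1 .
\end{equation}

\emph{Conclusion.} Write a real vector as $w=w_0+w_1$, with $w_0=\Pi w$. For real $x_0,x_1$ we have
\[
\frac{x_1^2}{\alpha'}-(x_0+x_1)^2\ge-\frac{x_0^2}{1-\alpha'},\qquad\frac{x_1^2}{\beta'}+(x_0+x_1)^2\ge\frac{x_0^2}{1+\beta'} .
\]
Combining these with \eqref{e:base}, \eqref{e:high} and \eqref{e:low},
\begin{align*}
w^\top(H'+2)w&\ge-\kappa|w_0|^2+\frac\delta2\kappa_1|w_1|^2+{\sum}'\Big(\frac{(g_p^\top w_0)^2}{1+\beta'}-\frac{(f_p^\top w_0)^2}{1-\alpha'}\Big)\\
&\ge(3-\oo(1))\kappa|w_0|^2+\frac\delta2\kappa_1|w_1|^2\ \ge\ \kappa|w|^2 .
\end{align*}
So the smallest eigenvalue of $H'$ is at least $-2+\kappa$. This completes the proof of Theorem \ref{t:beyond}. \qed

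\end{document}
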